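\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\BF{{\mathbb F}}
\def\BQ{{\mathbb Q}}
\def\BZ{{\mathbb Z}}
\def\CO{{\mathcal O}}
\def\CU{{\mathcal U}}
\def\CV{{\mathcal V}}
\def\ec{\prec_{\exists}}
\def\Rp{\textup{(R4$^{+}$)}}

\begin{document}
\title{On the elementary theory of certain valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce the model theory of $\BF_q((t))$ to a single lifting statement \Rp. It is a weak form of N\'eron desingularization over non-discrete valuation rings, and it strengthens the hypothesis (R4) under which the existential theory of $\BF_q((t))$ is known to be decidable. We show that \Rp\ implies that the \emph{full} theory of $\BF_q((t))$, with a constant for $t$, is axiomatized by extremality, model complete and decidable. It also implies that $\BF_q(t)^h$ is an elementary subfield of $\BF_q((t))$, and that the common theory of all non-archimedean local fields is decidable, with no bound on ramification. We do not prove \Rp. The unconditional results are a separation theorem for extensions of extremal fields, the necessity of the case of \Rp\ used for $\BF_q((t))$, and a reduction of the class of all $p$-adic fields to positive characteristic.
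\end{abstract}

\maketitle

\section{Introduction}

This paper concerns local fields whose ramification is not bounded, and their limits, the fields $\BF_q((t))$. For bounded ramification the first-order theory is well understood. The unramified case is due to Ax and Kochen \cite{AK} and Ershov \cite{E1}, and Basarab \cite{B} treated finite ramification by means of all the residue rings $\CO/\mathfrak m^n$. Lee and Lee proved that one residue ring is enough.

\begin{fact}\label{LL}\cite{LL}
Let $K_1,K_2$ be henselian fields of mixed characteristic $(0,p)$ with perfect residue fields and finite ramification index $e$, and let $n>e(1+ev_p(e))$. Then $K_1\equiv K_2$ if and only if their $n$-th residue rings are elementarily equivalent and so are their value groups.
\end{fact}

\noindent Imperfect residue fields are covered by \cite{ADJ}, and the optimal $n$ is found in \cite{LL2}. In all of these results $n>e$, so they give no algorithm that treats all $e$ at once. The following problem arises in the work of Derakhshan and Macintyre on adeles \cite{DM}.

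\begin{question}\label{Q1}
Is the set of sentences true in all finite extensions of $\BQ_p$ decidable\textup{?}
\end{question}

\noindent Kartas \cite{Ka2} obtained undecidability for the asymptotic theory after adding a cross-section. Letting $e$ grow leads to $\BF_q((t))$. Kuhlmann \cite{Ku1} showed that the obvious axioms for this field are incomplete. Extremality (Definition \ref{def:t}), a notion going back to Ershov \cite{E2}, has been proposed as the missing axiom; see \cite{AKP,AnK}.

\begin{question}\label{Q2}
Is $\BF_q((t))$ decidable\textup{?} Is it axiomatized by extremality\textup{?} Is the henselization $\BF_q(t)^h$ an elementary subfield\textup{?}
\end{question}

\noindent The last part is known after passing to perfect hulls \cite{JK}. For $\BF_q((t))$ itself, the decidability results we know of concern existential sentences and fragments close to them. Anscombe and Fehm \cite{AF} decided the existential theory without parameters. With the parameter $t$, Denef and Schoutens \cite{DS} did so assuming resolution of singularities. Anscombe, Dittmann and Fehm weakened that assumption to
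\begin{itemize}
\item[(R4)] Every large field $K$ is existentially closed in every extension that has a $K$-rational place.
\end{itemize}

\begin{fact}\cite{ADF}
If \textup{(R4)} holds, the existential theory of $(\BF_q((t)),t)$ is decidable.
\end{fact}

\noindent See \cite{AF2,Di,KK} for recent work around (R4).

We now state the hypothesis used here. Write $L\ec F$ if $L$ is existentially closed in $F$ as a ring. Call an extension $F/L$ of valued fields \emph{inert} if every finite-dimensional $L$-subspace of $F$ has a basis in $\CO_F$ whose residues are linearly independent over the residue field $Lv$.
\begin{itemize}
\item[\Rp] If $(L,v)$ is henselian of positive characteristic, $F/L$ is inert and $Lv\ec Fv$, then $L\ec F$.
\end{itemize}
Thus \Rp\ says that points lift from the residue field when the residue field accounts for the whole extension. It holds for discrete valuations by N\'eron desingularization, and it implies (R4) in positive characteristic (Remarks \ref{evidence} and \ref{R4}). Our main result answers both questions under this hypothesis.

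\begin{theorem}\label{main}
Assume \Rp.
\begin{enumerate}
\item The theory of $(\BF_q((t)),t)$ is model complete and decidable. It is axiomatized by saying that the field is extremal of characteristic $p$, that its residue field is $\BF_q$, and that $t$ has least positive value.
\item $\BF_q(t)^h\prec\BF_q((t))$.
\item The common theory of all non-archimedean local fields is decidable. So is that of all finite extensions of $\BQ_p$, for each $p$.
\end{enumerate}
\end{theorem}

\noindent This falls short of an unconditional answer. We have not been able to prove \Rp, nor to deduce it from resolution of singularities over fields. However, the case of \Rp\ needed for (1) and (2) is equivalent to the statement that the axioms in (1) form the expected model companion (Theorem \ref{equiv}).

Section \ref{prelim} fixes terminology and collects the facts we quote. Section \ref{separation} contains the central result, which is unconditional: a finitely generated extension of an extremal field becomes separated, in the sense of Baur, after an existentially closed enlargement of the base (Theorem \ref{sep}). This removes the immediate extensions on which the classical embedding arguments break down. Section \ref{AKE} passes from separated to inert extensions and proves the Ax-Kochen-Ershov principle. Section \ref{mixed} returns to mixed characteristic and reduces Question \ref{Q1}, again unconditionally, to the fields $\BF_q((t))$.

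\section{Preliminaries}\label{prelim}

For a valued field $(L,v)$ we write $\CO_L$, $vL$ and $Lv$ for the valuation ring, the value group and the residue field. The ultrapower of a structure or set $X$ by an ultrafilter $\CU$ is $X^{\CU}$. Fix a prime $p$.

\begin{definition}\label{def:t}
A \emph{$t$-field} is a valued field of characteristic $p$ with a distinguished element $t$ whose value, written $1$, is the least positive value. Extensions of $t$-fields preserve $t$.

A valued field $L$ is \emph{extremal} if for every $f\in L[X_1,\dots,X_n]$ the set $\{v(f(a)):a\in\CO_L^n\}$ has a maximum in $vL\cup\{\infty\}$.
\end{definition}

\noindent Extremality is expressed by a computable set of first-order axioms.

\begin{fact}\label{AKP}\cite{AKP}
An extremal field with a least positive value is henselian and defectless, and its value group is a $\BZ$-group. A henselian defectless field with value group $\BZ$ is extremal. In particular $k((t))$ and $k(t)^h$ are extremal for every field $k$.
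\end{fact}

\begin{remark}\label{basic}
\begin{enumerate}
\item If $L$ is an extremal $t$-field with perfect residue field, then every $t$-field $F\supseteq L$ is separable over $L$.
\item If $L\subseteq F$ are henselian $t$-fields and $L\ec F$, then $L$ is existentially closed in $F$ as a valued field.
\end{enumerate}
\end{remark}

\begin{proof}
(1) A finite subextension of $L^{1/p}/L$ is defectless, has trivial residue extension, and has ramification index at most $p$. So $L^{1/p}=L(t^{1/p})$. This is linearly disjoint from $F$ because $t\notin F^p$.

(2) Take a prime $\ell\neq p$. In a henselian $t$-field, $x\in\CO$ if and only if $1+tx^{\ell}$ is an $\ell$-th power. Also, $x\notin\CO$ if and only if $txy=1$ for some $y\in\CO$.
\end{proof}

\begin{definition}
A field is \emph{admissible} if it is perfect and its elementary diagram is model complete.
\end{definition}

\noindent Elementary extensions of admissible fields are admissible. Finite and algebraically closed fields are admissible. So are pseudo-finite fields: an extension of pseudo-finite fields is elementary as soon as one irreducible polynomial of each degree stays irreducible \cite{Ax}.

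\begin{definition}\cite{Ba,De}
Let $F/L$ be an extension of valued fields. Nonzero elements $e_1,\dots,e_r\in F$ are \emph{valuation independent} over $L$ if
$$v\Big(\sum c_ie_i\Big)=\min_i v(c_ie_i)\quad\text{for all }c_i\in L.$$
They are then a \emph{valuation basis} of their span. The extension is \emph{separated} if every finite-dimensional $L$-subspace of $F$ has a valuation basis.
\end{definition}

\noindent So $F/L$ is inert if and only if it is separated and $vF=vL$.

\begin{lemma}\label{bases}
Let $V\subseteq F$ be an $L$-subspace with valuation basis $e_1,\dots,e_r$.
\begin{enumerate}
\item For every subspace $W\subseteq V$, some valuation basis of $V$ contains a basis of $W$.
\item If $g\in F\setminus V$ and $h\in V$ maximizes $v(g-h)$, then $e_1,\dots,e_r,g-h$ are valuation independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $0\ne x=\sum c_je_j\in W$ and $i$ with $v(x)=v(c_ie_i)$. Exchanging $e_i$ for $x$ gives another valuation basis. Now apply induction to the intersection of $W$ with the span of the $e_j$, $j\neq i$.

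(2) For $x\in V$ we have $v(g-h+x)\le v(g-h)$. This forces $v(g-h+x)=\min\{v(g-h),v(x)\}$.
\end{proof}

We use Hensel's lemma in the following standard form.

\begin{fact}[Newton's lemma]\label{newton}
Let $L$ be henselian, $f_1,\dots,f_s\in\CO_L[Y_1,\dots,Y_n]$, and let $J$ be an $s\times s$ minor of the Jacobian matrix. Suppose that $a\in\CO_L^n$ and $\mu\in vL$ satisfy $v(f_i(a))\ge\mu>2v(J(a))$ for all $i$. Then the $f_i$ have a common zero $b\in\CO_L^n$ with $v(b_j-a_j)\ge\mu-v(J(a))$ for all $j$.
\end{fact}

\begin{remark}\label{evidence}
The conclusion of \Rp\ holds for $F/L$ in each of the following cases.
\begin{enumerate}
\item $\CO_F$ is a filtered colimit of smooth $\CO_L$-algebras. For $vL\cong\BZ$ this is supplied by N\'eron desingularization \cite[\S4]{Ar}.
\item $L$ is tame, or $L$ is defectless and $F/L$ has no transcendence defect.
\end{enumerate}
\end{remark}

\begin{proof}
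(1) Since $vF=vL$, every finitely generated $L$-subalgebra of $F$ has the form $A\otimes L$ with $A\subseteq\CO_F$ finitely generated over $\CO_L$. Being flat over a valuation ring, $A$ is finitely presented. So $A\to\CO_F$ factors through a smooth algebra $S$. As $S$ has an $Fv$-point, it has an $Lv$-point, which lifts to $\CO_L$ by Hensel's lemma.

(2) This is contained in Theorems 1.3 and 1.4 of \cite{Ku2}.
\end{proof}

\section{Separating extensions}\label{separation}

\textbf{Nothing in this section depends on \Rp.} An extension $F/L$ fails to be separated when an element of $F$ can be approximated better and better from a finite-dimensional subspace. Adding a limit of the approximations to $L$ does not suffice, since over an ultrapower the approximations simply continue. We use extremality to embed the enlarged field so that they cannot continue.

Let $L$ be an extremal $t$-field and $\CU$ an ultrafilter. Divide $\CO_L^{\CU}$ by the prime ideal of elements whose value exceeds all of $vL$. We call the fraction field $L'$ of the quotient a \emph{bounded ultrapower} of $L$. It is a $t$-field extending $L$, its residue field is $(Lv)^{\CU}$, and $vL$ is cofinal in $vL'$. Lifting polynomials and points to $\CO_L^{\CU}$ shows two things:
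\begin{itemize}
\item $L'$ is extremal;
\item if $f\in L[X_1,\dots,X_n]$ and $a$ maximizes $v\circ f$ on $\CO_L^n$, then $a$ maximizes $v\circ f$ on $\CO_{L'}^n$.
\end{itemize}

\begin{lemma}\label{special}
Let $L$ be an extremal $t$-field with perfect residue field and $L'$ a bounded ultrapower. Let $y\in\CO_{L'}^n$ with $y_1\ne0$. Then there is an $\CO_L$-algebra homomorphism $\phi:\CO_L[y]\to\CO_L$ with $v(\phi(y_1))\ge v(y_1)$.
\end{lemma}

\begin{proof}
Let $I\subseteq L[Y_1,\dots,Y_n]$ be the ideal of $y$ and $s$ its height. By Remark \ref{basic}(1), $L(y)/L$ is separable. Hence there are $f_1,\dots,f_s\in I$, an $s\times s$ minor $J$ of their Jacobian matrix, and a polynomial $h$, such that
$$J(y)h(y)\ne0\quad\text{and}\quad hI\subseteq(f_1,\dots,f_s).$$
We may take all coefficients in $\CO_L$; if $s=0$, take $J=h=1$. By cofinality, choose $c\in L^{\times}$ with $v(c)\ge v(J(y)h(y))$ and $v(c)\ge v(y_1)$. Put $y_0=c/(J(y)h(y))\in\CO_{L'}$, $d=tc^2$ and $m=s+2$. Define
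$$G_0=Y_1,\qquad G_i=f_i/d\quad(1\le i\le s),\qquad G_{s+1}=(Y_0Jh-c)/d,$$
and $G=\sum_{j<m}t^jG_j^m$. At any point, the nonzero summands of $G$ have distinct values, so
$$v(G)=\min_j\big(j+m\,v(G_j)\big).$$
In particular $v(G(y_0,y))=m\,v(y_1)$.

Let $(a_0,a)$ maximize $v\circ G$ on $\CO_L^{n+1}$. It also does so on $\CO_{L'}^{n+1}$, so $j+m\,v(G_j(a_0,a))\ge m\,v(y_1)$ for all $j$. Since $j<m$, it follows that $v(G_j(a_0,a))\ge v(y_1)\ge0$. Therefore
$$v(a_1)\ge v(y_1),\qquad v(f_i(a))\ge v(d),\qquad v(a_0J(a)h(a))=v(c).$$
The last equality gives $v(J(a))\le v(c)$ and $v(h(a))\le v(c)$. By Fact \ref{newton}, the $f_i$ have a common zero $b\in\CO_L^n$ with $v(b_j-a_j)>v(c)$ for all $j$. Then $h(b)\ne0$, so $b$ is a zero of $I$. Also $v(b_1)\ge v(y_1)$. Put $\phi(y)=b$.
\end{proof}

\begin{proposition}\label{overspill}
Let $L$ and $L'$ be as in Lemma \ref{special}, and let $\Sigma$ be a nonempty initial segment of $vL$. Then there is an embedding of valued fields $L'\to L^{\CV}$ over $L$, for some ultrafilter $\CV$, such that no $\gamma\in vL'$ with $\gamma>\Sigma$ is mapped into $\Sigma^{\CV}$.
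\end{proposition}

\begin{proof}
After a translation we may assume $0\in\Sigma$. For a finite set $Y\subseteq\CO_{L'}$, let $Y^+$ consist of its nonzero elements of value greater than $\Sigma$. Let $y_1$ be an element of $Y^+$ of least value, or $y_1=1$ if $Y^+$ is empty. Apply Lemma \ref{special} to the tuple formed by $y_1$, the elements of $Y$, and the quotients $y/y_1$ for $y\in Y^+$. We obtain $\phi_Y:\CO_L[Y]\to\CO_L$ with $v(\phi_Y(y))\ge v(y_1)>\Sigma$ for all $y\in Y^+$.

Let $\CV$ be an ultrafilter on the set of all such $Y$ which contains $\{Y:y\in Y\}$ for each $y$. The $\phi_Y$ define an $\CO_L$-algebra homomorphism $\CO_{L'}\to\CO_L^{\CV}$. It is injective, because every nonzero element of $\CO_{L'}$ divides a nonzero element of $\CO_L$. It is local, because $t$ generates both maximal ideals. So it extends to an embedding of valued fields, which has the stated property by construction.
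\end{proof}

\begin{definition}
A \emph{pair} $(L,F)$ is an extension of $t$-fields in which $L$ is extremal, $Lv$ is admissible and $Lv\ec Fv$. A pair $(L_1,F_1)$ is an \emph{enlargement} of $(L,F)$ if
\begin{itemize}
\item $L\subseteq L_1$ and $F\subseteq F_1$ as $t$-fields, and $F_1$ is the compositum $FL_1$;
\item $L\ec L_1$ and $Lv\prec L_1v$;
\item tuples from $F$ that are valuation independent over $L$ remain so over $L_1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{enlarge}
\begin{enumerate}
\item Let $(L,F)$ be a pair, and let $L_1\subseteq L^{\CV}$ be the image of a bounded ultrapower under an embedding of valued fields over $L$. Form $F_1=FL_1$ inside $F^{\CV}$. Then $(L_1,F_1)$ is an enlargement of $(L,F)$. We call it \emph{simple}.
\item The union of a sequence of successive enlargements is an enlargement of each of its terms.
\end{enumerate}
\end{lemma}

\begin{proof}
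(1) Both $L_1v$ and $(Lv)^{\CV}$ are elementary extensions of $Lv$. By admissibility and \L o\'s's theorem,
$$L_1v\prec(Lv)^{\CV}\ec(Fv)^{\CV}.$$
Hence $L_1v\ec F_1v$, and $(L_1,F_1)$ is a pair. The remaining conditions follow from $L_1\subseteq L^{\CV}$ and \L o\'s's theorem.

(2) Let the terms be $(L_n,F_n)$. Each $L_n$ is existentially closed in $\bigcup L_n$ as a valued field, by Remark \ref{basic}(2). So a point maximizing the value of a polynomial over $L_n$ still maximizes it over the union, and the union is extremal. The fields $L_nv$ form an elementary chain. The other conditions pass to unions directly.
\end{proof}

\begin{proposition}\label{best}
Let $(L,F)$ be a pair, let $e_1,\dots,e_r\in F$ be valuation independent over $L$, and let $g\in F$. After at most $r$ simple enlargements, the set
$$D=\Big\{v\Big(g-\sum_jc_je_j\Big):c\in L^r\Big\}\subseteq vF\cup\{\infty\}$$
has a maximum.
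\end{proposition}

\begin{proof}
Call an index $i$ \emph{finished} if there is $\delta_1\in D$ such that no $\delta\in D$ with $\delta\ge\delta_1$ lies in $vL+v(e_i)$. By \L o\'s's theorem, a finished index stays finished in a simple enlargement, with the same $\delta_1$.

Suppose that $D$ has no maximum. For $\delta\in D$ choose $c^{\delta}\in L^r$ with $v(g-\sum_jc_j^{\delta}e_j)=\delta$. For $\delta<\delta'$ we have
\begin{equation}\label{nest}
\min_j\big(v(c_j^{\delta'}-c_j^{\delta})+v(e_j)\big)=\delta.
\end{equation}
So $D$ is covered by the cosets $vL+v(e_j)$, and some index $i$ is not finished. It suffices to find a simple enlargement in which $i$ is finished.

We first construct a limit of the $c^{\delta}$. Let $L'$ be the bounded ultrapower given by an ultrafilter on $D$ that contains all nonempty final segments. For each $j$, the sets
$$B_j^{\delta}=\{c\in L:v(c-c_j^{\delta})+v(e_j)\ge\delta\}$$
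decrease as $\delta$ increases, by (\ref{nest}). If they have a common point, let $b_j\in L$ be one. Otherwise, for each $\delta$ there is $\delta'>\delta$ with $c_j^{\delta}\notin B_j^{\delta'}$. Then $v(c-c_j^{\delta})$ takes a constant value $\rho_j^{\delta}\in vL$ on $B_j^{\delta'}$, and $\rho_j^{\delta}+v(e_j)\ge\delta$. In this case let $b_j\in L'$ be the class of the family $(c_j^{\delta})_{\delta\in D}$. It satisfies $v(b_j-c_j^{\delta})=\rho_j^{\delta}$ for all $\delta$.

Next put
$$\Sigma=\{\gamma\in vL:\gamma+v(e_i)\le\delta\text{ for some }\delta\in D\}.$$
This initial segment is nonempty because $i$ is not finished. Embed $L'$ in $L^{\CV}$ by Proposition \ref{overspill}, and let $(L_1,F_1)$ be the resulting simple enlargement. In both cases of the construction, $v(b_j-c_j^{\delta})+v(e_j)\ge\delta$ holds in $F_1$ for all $\delta\in D$. As $D$ has no maximum,
$$\delta_1:=v\Big(g-\sum_jb_je_j\Big)>D.$$

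Suppose that $c\in L_1^r$ and $\gamma\in vL_1$ satisfy
$$v\Big(g-\sum_jc_je_j\Big)=\gamma+v(e_i)\ge\delta_1.$$
The inequality gives $\gamma>\Sigma$. The equality gives $\gamma\in\Sigma^{\CV}$, by \L o\'s's theorem. This contradicts the choice of the embedding. So $i$ is finished in $(L_1,F_1)$.
\end{proof}

\begin{theorem}[Separation theorem]\label{sep}
Every pair $(L,F)$ with $F/L$ finitely generated has an enlargement $(L_1,F_1)$ such that $F_1/L_1$ is separated.
\end{theorem}

\begin{proof}
Write $F=L(a)$ for a finite tuple $a$, and list the monomials in $a$ as $g_1,g_2,\dots$. Using Proposition \ref{best} and Lemma \ref{bases}(2), build successive enlargements so that in the $n$-th one the span of $g_1,\dots,g_n$ has a valuation basis. Let $(L_1,F_1)$ be their union. By Lemma \ref{enlarge}(2), the $L_1$-span of $g_1,\dots,g_n$ has a valuation basis for every $n$.

Since $F_1=L_1(a)$, multiplication by a common denominator carries any finite-dimensional $L_1$-subspace of $F_1$ into one of these spans. Lemma \ref{bases}(1) finishes the proof.
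\end{proof}

\section{Ax-Kochen-Ershov principle for extremal fields}\label{AKE}

Separated extensions behave well under base change; compare \cite[Chapter 12]{HHM}. We use this to turn new values into new residues.

\begin{lemma}\label{basechange}
Let $(F,w)$ be a separated extension of $(L,w)$. Suppose that $wL$ is divisible, that $Lw$ is infinite, and that $Lw\ec Fw$. Let $(M,w)$ be an extension of $(L,w)$, and fix an embedding of ordered groups $wF\subseteq wM$ over $wL$. Then $F\otimes_LM$ is a domain, and its fraction field $E$ carries a valuation for which $E/M$ is inert and $Mw\ec Ew$.
\end{lemma}

\begin{proof}
Write $z\in F\otimes_LM$ as $\sum e_i\otimes c_i$ with the $e_i$ valuation independent over $L$, and put
$$w(z)=\min_i\big(w(e_i)+w(c_i)\big).$$
If also $z=\sum x_j\otimes y_j$ with all $x_j$ in the span of the $e_i$, then expanding the $x_j$ gives $w(z)\ge\min_j(w(x_j)+w(y_j))$. Together with Lemma \ref{bases}(1), this shows that $w$ is well defined, satisfies the ultrametric inequality, and satisfies $w(zz')\ge w(z)+w(z')$.

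Consider the $Mw$-algebra $R=\{z:w(z)\ge0\}/\{z:w(z)>0\}$. For $\delta\in wF/wL$, let $R_{\delta}$ be spanned by the classes of the $x\otimes y$ with $w(x)\in\delta$ and $w(x)+w(y)=0$. Computing in valuation bases gives
$$R=\bigoplus_{\delta}R_{\delta},\qquad R_0=Fw\otimes_{Lw}Mw,$$
and each $R_{\delta}$ contains a unit. The group $wF/wL$ is torsion-free. Hence $R$ is a directed union of Laurent polynomial rings over $R_0$.

We claim that if $A\subseteq R$ is a finitely generated $Mw$-algebra and $z_1,\dots,z_n\in A$ are nonzero, then some $Mw$-algebra homomorphism $A\to Mw$ kills none of the $z_i$. Indeed, $A$ lies in a ring
$$(B\otimes_{Lw}Mw)[u_1^{\pm1},\dots,u_l^{\pm1}]$$
with $B\subseteq Fw$ finitely generated over $Lw$. From each $z_i$ pick a nonzero coefficient, and write it as $\sum_jb_{ij}\otimes m_{ij}$ with the $m_{ij}$ linearly independent over $Lw$ and $b_{i1}\ne0$. Since $Lw\ec Fw$, some homomorphism $B\to Lw$ over $Lw$ kills no $b_{i1}$. It turns the $z_i$ into nonzero Laurent polynomials over the infinite field $Mw$. Specializing the $u$'s proves the claim.

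By the claim, $R$ is a domain and $Mw\ec\operatorname{Frac}R$. Every finite value of $w$ on $F\otimes_LM$ lies in $wM$. Scaling by elements of $M$ therefore shows that $w$ is multiplicative. So $F\otimes_LM$ is a domain, and $w$ extends to a valuation on $E$ with $wE=wM$ and $Ew=\operatorname{Frac}R$. Finally, $E/M$ is separated, by clearing denominators and applying Lemma \ref{bases}(1).
\end{proof}

\begin{remark}\label{R4}
\Rp\ implies \textup{(R4)} in positive characteristic.
\end{remark}

\begin{proof}
Let $K$ be large, and let $w$ be a valuation on $F$ that is trivial on $K$ and has residue field $K$. A finite-dimensional $K$-subspace of $F$ has only finitely many values, so $F/K$ is separated by Lemma \ref{bases}(2). Let $M$ be an elementary extension of $K((x))$ whose value group contains a copy of $wF$. Then $K\ec M$ by largeness, and $M\ec\operatorname{Frac}(F\otimes_KM)$ by Lemma \ref{basechange} and \Rp. Hence $K\ec F$.
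\end{proof}

From now on, $w$ denotes the coarsening of the valuation of a $t$-field by the convex subgroup $\BZ\cdot1$.

\begin{theorem}\label{ec}
Assume \Rp. Then $L\ec F$ for every pair $(L,F)$.
\end{theorem}

\begin{proof}
We may assume that $F/L$ is finitely generated. If $(L_1,F_1)$ is an enlargement and $L_1\ec F_1$, then $L\ec F$. So by Theorem \ref{sep} we may assume that $F/L$ is separated. A valuation basis for $v$ is also one for $w$, so $(F,w)$ is separated over $(L,w)$. The group $wL$ is divisible by Fact \ref{AKP}.

The fields $Lw\subseteq Fw$ carry valuations induced by $v$, with value group $\BZ$, and $Lw$ is henselian. We check that this extension is inert. Lift finitely many elements of $Fw$ to $F$, and take a valuation basis $(e_i)$ for the $L$-span of the lifts. Scale the $e_i$ with $v(e_i)\in vL$ so that $v(e_i)=0$. The other $e_i$ have $w(e_i)\notin wL$ and do not contribute to $w$-residues. So the $w$-residues of the scaled $e_i$ span a space containing the given elements, and their $v$-residues are linearly independent over $Lv$. By Lemma \ref{bases}(1), $Fw/Lw$ is inert. Hence $Lw\ec Fw$ by \Rp.

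Let $M$ be an $|F|^+$-saturated elementary extension of $(L,v)$. A discretely ordered abelian group embeds in a $\BZ$-group with the same least positive element, and the theory of $\BZ$-groups with that element named is model complete. So $vF$ embeds in $vM$ over $vL$, and hence $wF$ embeds in $wM$ over $wL$. Let $E\supseteq F$ be given by Lemma \ref{basechange}. By \Rp\ for $(M,w)$ we have $M\ec E$. Thus $L\ec E$, and so $L\ec F$.
\end{proof}

\begin{corollary}\label{AKEcor}
Assume \Rp. Let $L$ and $N$ be extremal $t$-fields with $Lv$ admissible. In the language of valued fields with the constant $t$:
\begin{enumerate}
\item if $L\subseteq N$ and $Lv\prec Nv$, then $L\prec N$;
\item $L\equiv N$ if and only if $Lv\equiv Nv$;
\item $L$ is decidable if and only if $Lv$ is decidable.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Consider the theory of extremal $t$-fields that extend $L$ and whose residue field is an elementary extension of $Lv$. By admissibility, every extension of models of this theory is a pair. It is existentially closed by Theorem \ref{ec} and Remark \ref{basic}(2). Robinson's test shows that the theory is model complete.

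(2) Suppose that $k:=Lv\equiv Nv$. After replacing $N$ by an elementary extension, we may assume $k\prec Nv$. Every finitely generated subfield of $k$ is separably generated over $\BF_p$, so it lifts to $\CO_N$ by Hensel's lemma. By compactness, $k$ lifts to the valuation ring of some $N^*\succ N$. Then $k(t)^h$ embeds in $N^*$, and $k(t)^h\prec N^*$ by Fact \ref{AKP} and (1). The same argument applies to $L$. So $L\equiv k(t)^h\equiv N$. The converse is clear.

(3) By (2), the axioms of extremal $t$-fields together with the theory of $Lv$ form a complete theory. Conversely, $Lv$ is interpretable in $L$.
\end{proof}

\noindent Taking $Lv=\BF_q$ proves parts (1) and (2) of Theorem \ref{main}. The corollary applies equally to $\BF_p^{alg}((t))$.

Let $T_q$ be the theory of extremal $t$-fields with residue field $\BF_q$. The next statement is unconditional. It shows that the instance of \Rp\ used for $T_q$ cannot be avoided.

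\begin{theorem}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item $T_q$ is the model companion of the theory of $t$-fields with residue field $\BF_q$.
\item \Rp\ holds for the base fields $(M,w)$ with $M\models T_q$.
\end{enumerate}
If they hold, then so do parts \textup{(1)} and \textup{(2)} of Theorem \ref{main}.
\end{theorem}

\begin{proof}
Assume (2). In the proof of Theorem \ref{ec} with $Lv=\BF_q$ we have $Fv=Lv$, so the inert extension $Fw/Lw$ is trivial. Hence that proof uses only (2). Applying it to $F^h$ and using Remark \ref{basic}(2), we see that a model of $T_q$ is existentially closed, as a valued field, in every $t$-field $F$ over it with residue field $\BF_q$. So $T_q$ is model complete. For any $t$-field $F$ with residue field $\BF_q$, the henselization $F^h$ contains $\BF_q(t)^h\models T_q$, so $F$ embeds in an elementary extension of $\BF_q(t)^h$. This proves (1). As $\BF_q(t)^h$ embeds in every model of $T_q$, the last assertion follows too.

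Assume (1). Let $M\models T_q$, and let $E$ be inert over $(M,w)$ with $Mw\ec Ew$. Embed the field $Ew$ over $Mw$ in an ultrapower of the $t$-field $Mw$. Composing valuations makes $E$ a $t$-field over $M$ with residue field $\BF_q$. Models of a model companion are existentially closed, so $M\ec E$.
\end{proof}

\begin{corollary}\label{allq}
Assume \Rp. The set of sentences true in $(\BF_q((t)),t)$ for all prime powers $q$ is decidable.
\end{corollary}

\begin{proof}
Let $T$ say that the field is extremal of equal characteristic, that $t$ has least positive value, and that the residue field satisfies the theory of finite fields. The latter theory is decidable \cite{Ax}, so $T$ is computably axiomatized. The residue field of a model of $T$ is finite or pseudo-finite, and its theory determines the theory of the model. In positive characteristic this is Corollary \ref{AKEcor}(2). In characteristic $0$ it is the classical principle \cite{AK,E1}, which applies by Fact \ref{AKP}.

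By compactness, every sentence $\varphi$ is equivalent modulo $T$ to a sentence $\psi$ about the residue field, and $\psi$ can be found by searching through proofs. It remains to decide whether $\psi$ holds in all finite fields, which is possible by \cite{Ax}.
\end{proof}

\section{Finitely ramified fields of unbounded ramification}\label{mixed}

The following result of van den Dries replaces Fact \ref{LL} when $e$ is unbounded. A proof is given in \cite[\S2]{Ka1}.

\begin{fact}\label{vdD}
Two henselian fields of mixed characteristic $(0,p)$ are elementarily equivalent if their rings $\CO/p^n\CO$ are elementarily equivalent for every $n$, and their value groups are elementarily equivalent with $v(p)$ named.
\end{fact}

\noindent Kartas \cite{Ka1} combined this with Witt vectors to transfer decidability from a perfectoid field of characteristic $p$ to its untilts. We follow that pattern. Since $\BF_q[[t]]$ is not perfect, we work in a definable subring of its Witt vectors.

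Put $R=\BF_q[[t]]$ and $C=W(\BF_q)[[T]]$. Let $f\mapsto\bar f$ be the reduction map $C\to R$ with $\bar T=t$.

\begin{lemma}\label{cohen}
Fix $p$ and $n$. The ring $C/p^nC$, its element $T$ and the reduction map to $R$ are interpretable in $(R,t)$. The formulas can be computed from $p$ and $n$, and do not depend on the power $q$ of $p$.
\end{lemma}

\begin{proof}
Let $\iota:C\to W_n(R)$ be the continuous $W(\BF_q)$-algebra homomorphism with $\iota(T)=[t]$. The zeroth coordinate of $\iota(f)$ is $\bar f$. For $j<n$, the $j$-th coordinate of $\iota(p^jf)$ is $\bar f^{p^j}$. So $\iota$ has kernel $p^nC$, and it suffices to define its image.

Put $Q=p^{n-1}$. Since $R=\bigoplus_{i<Q}t^iR^Q$, every element of $C$ is congruent modulo $p^n$ to a sum $\sum_{j<n}\sum_{i<Q}p^jT^if_{ij}^Q$ with $f_{ij}\in C$. If two Witt vectors over $R$ agree in their first $l\ge1$ coordinates, their $p$-th powers agree in the first $l+1$. Hence $\iota(f)^Q=[\bar f]^Q$, and
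$$\iota(C)=\Big\{\sum_{j<n}\sum_{i<Q}p^j[t]^i[x_{ij}]^Q:x_{ij}\in R\Big\}.$$
This set and the ring operations of $W_n(R)$ are defined by formulas of the required kind.
\end{proof}

\begin{lemma}\label{param}
The valuation rings of the finite extensions of $\BQ_p$ with residue field $\BF_q$ are, up to isomorphism, the rings $C/(p-f)$ with $f\in TC\setminus pC$. The ramification index of $C/(p-f)$ is $v(\bar f)$.
\end{lemma}

\begin{proof}
For such $f$, the elements $p-f$ and $T$ generate the maximal ideal of the two-dimensional regular local ring $C$. So $C/(p-f)$ is a complete discrete valuation ring with residue field $\BF_q$. Its quotient by $p$ is $R/(\bar f)$, which has finite length $v(\bar f)$.

Conversely, let $\CO$ be such a valuation ring, with uniformizer $\pi$. The map $C\to\CO$, $T\mapsto\pi$, is onto. So $p=f(\pi)$ for some $f\in TC$, and $f\notin pC$ because $p\notin p\pi\CO$. The resulting surjection $C/(p-f)\to\CO$ of discrete valuation rings is an isomorphism.
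\end{proof}

\begin{theorem}\label{transfer}
The set of sentences true in all finite extensions of all the fields $\BQ_p$ is Turing reducible to the set of sentences true in all the fields $(\BF_q((t)),t)$.
\end{theorem}

\begin{proof}
Let $\varphi$ be a sentence in the language of valued fields. In henselian fields of residue characteristic $0$ whose value group is a $\BZ$-group, $\varphi$ is equivalent to a sentence $\psi$ about the residue field. Search for $\psi$ and for a proof of this equivalence. The proof uses only finitely many of the axioms $v(p)=0$. So it yields $p_0$ such that $\varphi\leftrightarrow\psi$ holds in every finite extension of $\BQ_p$ with $p>p_0$. By \cite{Ax} we can decide whether $\psi$ holds in all finite fields of characteristic greater than $p_0$.

Now fix $p\le p_0$. By Fact \ref{vdD} and compactness, in henselian fields of mixed characteristic $(0,p)$ the sentence $\varphi$ is equivalent to a Boolean combination of sentences about one ring $\CO/p^n\CO$ and sentences about the value group with $v(p)$ named. Such a combination can again be found by search. For $\CO=C/(p-f)$, these two structures are
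$$C/(p^n,p-f)\qquad\text{and}\qquad(\BZ,+,<,v(\bar f)).$$
By Lemma \ref{cohen}, both are interpreted in $(\BF_q((t)),t)$, uniformly in $q$, with the class of $f$ in $C/p^nC$ as a parameter. As $f$ runs over $TC\setminus pC$, this class runs over the multiples of $T$ with nonzero reduction, which form a definable set.

Quantify universally over the parameter. By Lemma \ref{param}, we obtain a sentence $\varphi_p$ that holds in $(\BF_q((t)),t)$, for $q$ a power of $p$, exactly when $\varphi$ holds in all finite extensions of $\BQ_p$ with residue field $\BF_q$. It remains to ask the oracle about the finitely many sentences $(p=0)\to\varphi_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Combine Corollary \ref{allq} with Theorem \ref{transfer}. To restrict to one prime $p$, replace $\varphi$ by $(v(p)>0)\to\varphi$.
\end{proof}

By Remark \ref{evidence}(1), a positive answer to the following question of commutative algebra would make Theorem \ref{main} unconditional.

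\begin{question}
Let $F/L$ be an inert extension with separable residue field extension. Is $\CO_F$ a filtered colimit of smooth $\CO_L$-algebras\textup{?}
\end{question}

\end{document}
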